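\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\bigl\langle #1\bigr\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{scheme}{Scheme}

\begin{document}

\title[The stochastic wave equation with H\"older drift]{The stochastic semilinear wave equation with H\"older drift: sharp uniqueness threshold and time discretization of optimal order}
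\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semilinear wave equation in dimension $d\le 3$, forced by finitely many Brownian motions, when the drift is only H\"older continuous with exponent $\alpha$. Without noise, uniqueness may fail for every $\alpha<1$. We prove that a pointwise nondegenerate additive noise, for instance a single Brownian motion, restores strong well-posedness for $\alpha>\frac12$, and that it does not for $\alpha<\frac12$. This also improves the exponent $\frac23$ known for second order stochastic ordinary differential equations. For $\alpha>\frac12$, a randomized splitting scheme converges with the optimal strong order $\alpha+\frac12$; in particular, order $\frac32$ only needs a Lipschitz drift. The analysis rests on a two-point smoothing estimate along light rays and on the energy flux through light cones.
\end{abstract}

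\maketitle

\noindent
\textbf{Keywords and phrases:} stochastic semilinear wave equation, H\"older drift, regularization by noise, pathwise uniqueness, time discretization, strong convergence rates.

\medskip
\noindent
\textbf{AMS subject classification (2020):} 60H15, 60H35, 60H50, 65C30, 35L71.

\section{Introduction}\label{sec-1}

Let $1\le d\le 3$, $m\ge1$ and $T>0$. We are interested in the solvability and the numerical approximation of the $\bR^m$-valued problem
\begin{equation}\label{swe}
\begin{cases}
\p_t^2u-\Delta u=F(t,x,u)+\p_tW\qquad&\mbox{in }(0,T)\times\bR^d,\\
u(0,\cdot)=u_0,\quad \p_tu(0,\cdot)=v_0&\mbox{in }\bR^d,
\end{cases}
\end{equation}
where $W(t,x)=\sum_{j=1}^Me_j(x)\beta_j(t)$ is a finite dimensional Wiener process. The drift $F$ is bounded and H\"older continuous with exponent $\alpha\in(0,1]$, and no further regularity is assumed. Periodic problems are included. If $F$, $W$ and the data do not depend on $x$, then the spatially constant solutions of \eqref{swe} are the solutions of the kinetic equation
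\begin{equation}\label{sde}
\dd X=V\,\dd t,\qquad \dd V=F(t,X)\,\dd t+\dd W .
\end{equation}
The following example shows that any positive result has to use the noise.

\begin{example}\label{peano}
Let $m=1$, $\alpha<1$, $F(u)=\min\{|u|,1\}^\alpha$ and $u_0=v_0=0$. For $W\equiv0$, both $u\equiv0$ and $u=c_\alpha t^{2/(1-\alpha)}$, with a suitable $c_\alpha>0$, solve \eqref{swe} for small times.
\end{example}

The strong approximation of stochastic wave equations with Lipschitz coefficients is well developed; see \cite{Walsh,ACLW}. For finite dimensional multiplicative noise, Feng, Panda and Prohl \cite{FPP} reached the order $\frac32$ for coefficients with three bounded derivatives, and further schemes of this order are given in \cite{FLV}. Later and related works treat rough initial data \cite{CLS} or superlinear coefficients \cite{CHJS,LWX,Klioba}. In all of them, the drift is at least locally Lipschitz. However, one of the experiments in \cite[Sec.~6]{FPP} uses a drift made of square roots, and no loss of order is observed. This raises two questions. How irregular may the drift be before the problem ceases to determine a solution? And which order of convergence survives until then?

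Uniqueness for wave equations with irregular drift is known for space-time white noise in one dimension. Masiero and Priola \cite{MP} obtain it for a class of H\"older drifts with $\alpha>\frac23$, and bounded measurable drifts are treated in \cite{BDMP} for equations driven by the Brownian sheet. For white noise, Girsanov's theorem removes the drift. This is impossible in \eqref{swe}, where the noise has $M$ directions and the drift has infinitely many. For the ordinary equation \eqref{sde}, the strong well-posedness results that we know of require the exponent $\frac23$ in the position variable \cite{CdR,WZ,FFPV}; they allow $F$ to depend on $V$ as well. The same exponent results from stochastic sewing for a noise with the regularity of integrated Brownian motion \cite{Ger}.

Assume that the noise is nondegenerate at each point $x$. For $m=1$, the choice $W(t,x)=\beta_1(t)$ is allowed. We prove the following.
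\begin{itemize}
\item[1)] For $\alpha>\frac12$, problem \eqref{swe} has a pathwise unique strong solution, which depends Lipschitz continuously on the data; see Theorem \ref{thm-wp}. To our knowledge, this is the first result on regularization by finite dimensional noise for wave equations with H\"older drift, and the range $\frac12<\alpha\le\frac23$ is new even for \eqref{sde}.
\item[2)] For $\alpha>\frac12$, Scheme \ref{scheme} below converges with order $\alpha+\frac12$ in all moments, uniformly in time and space; see Theorem \ref{thm-rate}. This order is optimal in the class of $\alpha$-H\"older drifts.
\item[3)] For every $\alpha<\frac12$, there is a drift for which pathwise uniqueness fails in \eqref{swe} and \eqref{sde} has no strong solution; see Theorem \ref{thm-neg}. For $m=2$ the drift may be chosen autonomous.
\end{itemize}
Thus the attainable order decreases from $\frac32$ to $1$ as $\alpha$ goes from $1$ to $\frac12$, and below $\frac12$ there may be no strong solution to approximate. We do not treat the endpoint $\alpha=\frac12$, multiplicative noise, boundaries, or drifts that depend on $\p_tu$. In particular, the experiment in \cite{FPP} motivates our results but is not covered by them.

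Let $S(t)$ be the group of the free wave equation, acting on pairs $(u,\p_tu)$. The scheme alternates linear steps and impulses. It uses the increments of $W$ together with time-weighted increments as in \cite{FPP}, and it evaluates the drift at random times as in \cite{KW}.

\begin{scheme}\label{scheme}
Let $k=T/N\le1$ and $t_n=nk$. Let $\xi_0,\dots,\xi_{N-1}$ be independent of each other and of $W$, with $\xi_n$ uniformly distributed in $(t_n,t_{n+1})$. Put $\xi_{-1}=0$, $\xi_N=T$ and $(U^{-1},V^{-1})=(u_0,v_0)$. For $0\le n\le N$ and $\xi_{n-1}<t\le\xi_n$, set
\begin{equation}\label{lin-step}
\begin{pmatrix}U_k(t)\\ V_k(t)\end{pmatrix}
=S(t-\xi_{n-1})\begin{pmatrix}U^{n-1}\\ V^{n-1}\end{pmatrix}
+\begin{pmatrix}\int_{\xi_{n-1}}^t(t-r)\,\dd W(r)\\ W(t)-W(\xi_{n-1})\end{pmatrix},
\end{equation}
and then, if $n<N$,
\begin{equation}\label{kick}
U^n=U_k(\xi_n),\qquad V^n=V_k(\xi_n)+k\,F(\xi_n,\cdot,U^n).
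\end{equation}
We also put $U_k(0)=u_0$.
\end{scheme}

Each step needs one evaluation of $F$ and $2M$ Gaussian random variables.

Section \ref{sec-2} collects notation and assumptions. Section \ref{sec-3} introduces the solution concept and states the well-posedness result. The stability estimate on which the positive results rest is proved in Section \ref{sec-4}, and the convergence rate in Section \ref{sec-5}. Section \ref{sec-6} contains the counterexample. Two auxiliary lemmas are proved in Appendix \ref{app}.

\section{Preliminaries and Assumptions}\label{sec-2}

\subsection{Notation and useful results}

We write $\|\cdot\|_p$ for the norm in $L^p(\Omega)$, $\|\cdot\|_\infty$ for the supremum norm of a function, and $\bE_s:=\bE[\,\cdot\,|\cF_s]$. The mean over $\theta\in\mathbb S^2$ is denoted by $\av{\cdot}$. Positive constants $c,C$ may change from line to line. They never depend on frequencies, on step sizes, or on points in space-time.

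A function on $\bR^d$ is regarded as a function on $\bR^3$ that is constant in the remaining variables. All constructions below preserve this property, so we take $d=3$ from now on. Kirchhoff's formula for the wave propagator reads
$$G_t\varphi(x):=t\,\av{\varphi(x+t\theta)}\quad(t\ge0),\qquad G_t:=0\quad(t<0),$$
and we put $\cG f(t):=\int_0^tG_{t-r}f(r)\,\dd r$. Note that $\|G_t\varphi\|_\infty\le t\|\varphi\|_\infty$.

Given an apex $(t_0,x_0)\in(0,T]\times\bR^3$, we restrict a field $\varphi$ to the rays of the backward light cone by
$$\varphi_\theta(r):=\varphi\bigl(r,x_0+(t_0-r)\theta\bigr),\qquad 0\le r\le t_0,\quad\theta\in\mathbb S^2 .$$
Then
\begin{equation}\label{rays}
G_{t_0-r}\varphi(r)(x_0)=(t_0-r)\av{\varphi_\theta(r)} .
\end{equation}

\subsubsection{The energy flux}
The gradient of $G_tf$ cannot be bounded pointwise by $\|f\|_\infty$. Its derivative along the rays can be bounded on average.

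\begin{lemma}\label{lem-flux}
Let $f\in C_b(\bR^3)$, $0\le\rho\le r_1<r_2\le t_0$, and $\phi(t,x):=G_{t-\rho}f(x)$. For almost every $\theta$, the function $\phi_\theta$ is locally absolutely continuous on $[0,t_0)$, and
\begin{equation}\label{flux}
\int_{r_1}^{r_2}(t_0-r)^2\av{|\p_r\phi_\theta(r)|^2}\,\dd r\le C\|f\|_\infty^2\,(t_0-\rho)^2\min\{r_2-\rho,\,t_0-r_1\}.
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app}.

\subsubsection{Martingales}
Let $q\ge2$ and let $(\cH_i)$ be a filtration. Suppose that $d_i\in L^q(\Omega)$ is $\cH_{i+3}$-measurable and $\bE[d_i|\cH_i]=0$. Burkholder's inequality, applied to the three residue classes of $i$, gives
\begin{equation}\label{burk}
\Bigl\|\sum_id_i\Bigr\|_q\le C\Bigl\|\Bigl(\sum_i|d_i|^2\Bigr)^{1/2}\Bigr\|_q\le C\Bigl(\sum_i\|d_i\|_q^2\Bigr)^{1/2}.
\end{equation}

\subsubsection{Frequency localization}
A bounded function $\varphi$ on $\bR^m$ \emph{has frequency} $\lambda\ge1$ if its Fourier transform is supported in the annulus with radii $\lambda/2$ and $2\lambda$. In this case, by \cite[Lemmas 2.1 and 2.4]{BCD},
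\begin{equation}\label{bern}
\|\nabla^l\varphi\|_\infty\le C\lambda^l\|\varphi\|_\infty\quad(l=1,2),\qquad \|e^{\varsigma\Delta}\varphi\|_\infty\le Ce^{-c\varsigma\lambda^2}\|\varphi\|_\infty\quad(\varsigma>0).
\end{equation}

\subsection{Assumptions}
Let $(\Omega,\cF,\{\cF_t\},\bP)$ be a stochastic basis with complete filtration.

\smallskip\noindent
{\bf (A1)} $u_0\in C_b^2(\bR^d;\bR^m)$ and $v_0\in C_b^1(\bR^d;\bR^m)$ are deterministic.

\smallskip\noindent
{\bf (A2)} $W=\sum_{j=1}^Me_j\beta_j$, where $(\beta_1,\dots,\beta_M)$ is a standard $\{\cF_t\}$-Brownian motion, $e_j\in C_b^2(\bR^d;\bR^m)$, and for some $c_0>0$
$$\sum_{j=1}^M\bigl(e_j(x)\cdot\zeta\bigr)^2\ge c_0|\zeta|^2\qquad\forall\,x\in\bR^d,\ \zeta\in\bR^m .$$

\noindent
{\bf (A3)} $F:[0,T]\times\bR^d\times\bR^m\to\bR^m$ is bounded and uniformly H\"older continuous with exponent $\alpha\in(0,1]$. For $\alpha=1$ this means Lipschitz continuity.

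\section{Definition and properties of solutions}\label{sec-3}

The solution of \eqref{swe} with $F\equiv0$ is the Gaussian field
$$z(t):=\p_tG_tu_0+G_tv_0+\sum_{j=1}^M\int_0^tG_{t-r}e_j\,\dd\beta_j(r).$$
Integration by parts in the stochastic integral, together with $\p_t^2G_te_j=G_t\Delta e_j$, shows that $z$ has $C^1$ paths and
\begin{equation}\label{z-lip}
\|\nabla_{t,x}z\|_\infty\le C\Lambda,\qquad \Lambda:=1+\max_j\sup_{t\le T}|\beta_j(t)| .
\end{equation}
For a field $u$, we abbreviate $F(u)(t,x):=F(t,x,u(t,x))$.

\begin{definition}
A solution of \eqref{swe} is an adapted field $u$ with continuous paths on $[0,T]\times\bR^d$ such that $u=z+\cG F(u)$ holds $\bP$-a.s. It is called strong if it is adapted to the completed filtration generated by $\beta_1,\dots,\beta_M$.
\end{definition}

\begin{theorem}\label{thm-wp}
Assume {\bf (A1)}--{\bf (A3)} with $\alpha>\frac12$. Then \eqref{swe} has a strong solution $u$, and every solution coincides with $u$, $\bP$-a.s. If $u'$ is the solution with data $(u_0',v_0')$, then for every $p<\infty$
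\begin{equation}\label{lip-data}
\sup_{t,x}\|u(t,x)-u'(t,x)\|_p\le C\bigl(\|u_0-u_0'\|_{C_b^1}+\|v_0-v_0'\|_\infty\bigr).
\end{equation}
\end{theorem}

The proof is given at the end of Section \ref{sec-4}. The solution constructed there is spatially constant if $F$, $W$ and the data are. Hence we obtain the following.

\begin{corollary}
Let $W$ be a Brownian motion in $\bR^m$, and let $F$ be bounded and $\alpha$-H\"older continuous on $[0,T]\times\bR^m$ with $\alpha>\frac12$. Then \eqref{sde} has a pathwise unique strong solution for every initial value.
\end{corollary}

\subsection{Predictability of the drift part}
The next definition lists all that we use about $u-z$. It will also apply to the numerical solution.

\begin{definition}\label{def-adm}
A bounded, adapted, continuous field $w$ is \emph{admissible} with constant $K$ if for every $s\in[0,T]$ there is an $\cF_s$-measurable continuous field $w^s$ on $[0,T]\times\bR^3$ such that, $\bP$-a.s.,
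\begin{equation}\label{W1}
|w(t,x)-w^s(t,x)|\le K(t-s)_+^2\qquad\forall\,t,x,
\end{equation}
and, for every apex $(t_0,x_0)$ and every $h>0$ with $s+2h\le t_0$,
\begin{equation}\label{W2}
\int_s^{s+h}\av{|\p_r(w-w^s)_\theta(r)|^2}\,\dd r\le K^2h^3 .
\end{equation}
Here $(w-w^s)_\theta$ is required to be absolutely continuous on $[s,s+h]$ for almost every $\theta$.
\end{definition}

Convex combinations of admissible fields are admissible. Adding a bounded continuous deterministic field does not change $K$.

\begin{lemma}\label{lem-adm}
If $f$ is a bounded, adapted, continuous field, then $w=\cG f$ is admissible with $K=C\|f\|_\infty$.
\end{lemma}

\begin{proof}
Take $w^s(t):=\int_0^sG_{t-\rho}f(\rho)\,\dd\rho$. Then \eqref{W1} is immediate. If $s\le\rho\le r\le s+h$ and $s+2h\le t_0$, then $t_0-\rho\le2(t_0-r)$. Therefore \eqref{flux} gives, for $\phi=G_{\cdot-\rho}f(\rho)$,
\begin{equation}\label{flux2}
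\int_s^{s+h}\av{|\p_r\phi_\theta|^2}\,\dd r\le Ch\|f\|_\infty^2 .
\end{equation}
Minkowski's inequality in $\rho\in[s,s+h]$ yields \eqref{W2}.
\end{proof}

\subsection{Unpredictability of the noise part}
The field $\Gamma^s:=z-\bE_sz$ is centered Gaussian and independent of $\cF_s$. Along a ray, its value and its slope are jointly nondegenerate.

\begin{lemma}\label{lem-gauss}
Assume {\bf (A2)}. There is $h_0\in(0,1]$ such that the following holds whenever $0<\ell\le h\le h_0$, $0\le s\le r-h$ and $r+\ell\le t_0$. Put $\Gamma_1:=\Gamma_\theta^s(r)$ and $\Gamma_2:=\Gamma^s_\theta(r+\ell)$.
\begin{itemize}
\item[$(i)$] For bounded measurable $\Psi$ on $\bR^{2m}$ and $y_1,y_2\in\bR^m$,
$$\bigl|\bE\Psi(\Gamma_1+y_1,\Gamma_2+y_2)-\bE\Psi(\Gamma_1,\Gamma_2)\bigr|\le C\|\Psi\|_\infty\Bigl(\frac{|y_1|}{h^{3/2}}+\frac{|y_2-y_1|}{\ell\,h^{1/2}}\Bigr).$$
\item[$(ii)$] If $\varphi_1,\varphi_2$ have frequency $\lambda$ and are bounded by $1$, then for all $y_1,y_2\in\bR^m$,
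$$|\bE\varphi_1(\Gamma_1+y_1)|\le Ce^{-ch^3\lambda^2},\qquad\bigl|\bE\bigl[\varphi_1(\Gamma_1+y_1)\varphi_2(\Gamma_2+y_2)\bigr]\bigr|\le Ce^{-ch\ell^2\lambda^2}.$$
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{app}.

\section{Stability Analysis}\label{sec-4}

Throughout this section we assume {\bf (A1)}--{\bf (A3)} with $\alpha\in(\frac12,1]$, and we fix $p\ge4$. We put
\begin{equation}\label{exponents}
\gamma:=\tfrac32-\alpha\in[\tfrac12,1),\qquad \nu:=\min\{\tfrac12,\tfrac23\gamma\}>1-\alpha,
\end{equation}
and we fix $\eps\in(0,\frac16)$ with $\nu-4\eps>1-\alpha$. For a bounded, adapted, continuous field $\delta$, let $\delta^s$ be a jointly measurable version of $\bE_s\delta$. Errors are measured in the norm
$$\nn{\delta}_b:=\sup_{t\le b,\,x}\|\delta(t,x)\|_p+\sup_{s<t\le b,\,x}\frac{\|\delta(t,x)-\delta^s(t,x)\|_p}{(t-s)^\gamma}.$$
We shall use that $\|Y-\bE_sY\|_p\le2\|Y-Y'\|_p$ for every $\cF_s$-measurable $Y'$.

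A \emph{symbol of frequency $\lambda$} is a deterministic measurable function $g(r,\theta,y)$ with $|g|\le1$ such that each $g(r,\theta,\cdot)$ has frequency $\lambda$. The following lemma is the main estimate of the paper.

\begin{lemma}\label{lem-key}
Let $u=z+w$, where $w$ is admissible with constant $K$. Fix an apex and $0\le a<b\le t_0$. Let $\delta$ be real-valued with $\nn{\delta}_b\le1$, let $g$ be a symbol of frequency $\lambda\ge1$, and put
$$f_\theta(r):=g\bigl(r,\theta,u_\theta(r)\bigr)\,\delta_\theta(r),\qquad\tau:=\lambda^{-\frac23+\eps}.$$
There is a constant $C=C(p,\alpha,\eps,K,T,m,e_1,\dots,e_M)$ with the following properties.
\begin{itemize}
\item[$(i)$] For non-overlapping deterministic intervals $I_i\subset[a,b]$ of length at most $\tau$,
$$\Bigl\|\Bigl(\sum_i\Bigl\langle\Bigl|\int_{I_i}f_\theta(r)\,\dd r\Bigr|^2\Bigr\rangle\Bigr)^{1/2}\Bigr\|_p\le C\lambda^{-\frac12+2\eps}.$$
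\item[$(ii)$] There holds
$$\Bigl\|\int_a^b\av{f_\theta(r)}\,\dd r\Bigr\|_p\le C\lambda^{-\nu+4\eps}.$$
\end{itemize}
\end{lemma}

\begin{remark}
{\bf 1.} Over a time $\tau$ the noise displaces $u$ by about $1/\lambda$, so the integrals of $f$ over blocks of length $\tau$ are almost martingale differences. Bounding each block by $\tau$ gives the gain $\tau^{1/2}\approx\lambda^{-1/3}$, which corresponds to the exponent $\alpha>\frac23$. Part $(i)$ shows that a typical block is much smaller than $\tau$, because the slope of $u_\theta$ is random as well. The resulting gain of half a derivative is analogous to velocity averaging \cite{GLPS}. Averaging in the velocity is also used in \cite{CJ} for deterministic Newtonian flows with rough forces.

\smallskip\noindent
{\bf 2.} Conditioning on dyadic time scales, combined with Gaussian smoothing, is the method of \cite{Davie,Le,Ger}. Here it is applied to a two-point function, and so we must control the influence of the drift on the slope of $u_\theta$. No pointwise bound is available for $d=3$. But the slope is tangential to the light cone, and the flux bound \eqref{W2} suffices.
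\end{remark}

\begin{proof}[Proof of Lemma \ref{lem-key}]
{\bf 1) Proof of $(i)$.} Expanding the squares, we find
$$\sum_i\Bigl\langle\Bigl|\int_{I_i}f_\theta\,\dd r\Bigr|^2\Bigr\rangle=2\int_0^\tau J(\ell)\,\dd\ell,\qquad J(\ell):=\int_{[a,b-\ell]}c_\ell(r)\av{f_\theta(r)f_\theta(r+\ell)}\,\dd r,$$
where $c_\ell(r)=1$ if $r$ and $r+\ell$ lie in the same $I_i$, and $c_\ell(r)=0$ otherwise. We claim that
\begin{equation}\label{two-point}
\|J(\ell)\|_{p/2}\le C\min\bigl\{1,\lambda^{3\eps}(\lambda\ell)^{-1}\bigr\},\qquad0<\ell\le\tau .
\end{equation}
The integral of the right-hand side over $(0,\tau)$ is at most $C\lambda^{-1+4\eps}$, so \eqref{two-point} implies $(i)$.

The bound by $C$ is trivial. Fix $\ell$, and let $h_*$ be the smallest number of the form $2^j\tau$, $j\ge0$, with $h_*(\lambda\ell)^2\ge\lambda^\eps$. Since $\tau(\lambda\ell)^2\le\lambda^{3\eps}$, we have
\begin{equation}\label{hstar}
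\tau\le h_*\le2\lambda^{3\eps}(\lambda\ell)^{-2}.
\end{equation}
If $h_*>h_0$, then \eqref{two-point} follows from the trivial bound. So let $h_*\le h_0$.

For a field $\varphi$, define the following functions of $(r,\theta)$:
$$\Pi[\varphi]:=\varphi_\theta(r)\,\varphi_\theta(r+\ell),\qquad\Pi_g[\varphi]:=g\bigl(r,\theta,\varphi_\theta(r)\bigr)\,g\bigl(r+\ell,\theta,\varphi_\theta(r+\ell)\bigr).$$
Then $f_\theta(r)f_\theta(r+\ell)=\Pi_g[u]\,\Pi[\delta]$. For $s\le r\le b-\ell$,
\begin{equation}\label{Pi}
\|\Pi[\delta]\|_{p/2}\le1,\qquad\|\Pi[\delta^s]\|_{p/2}\le1,\qquad\|\Pi[\delta]-\Pi[\delta^s]\|_{p/2}\le2(r+\ell-s)^\gamma .
\end{equation}
Put
$$Q^s:=\bE_s\bigl[\Pi_g[z+w^s]\bigr]\,\Pi[\delta^s].$$
For $h=2^j\tau\le h_*$, let $s_h(r):=a+h(\lfloor(r-a)/h\rfloor-1)$, so that $h\le r-s_h(r)<2h$. Define
$$J_h:=\int_{[a+h,\,b-10h]}c_\ell(r)\av{Q^{s_h(r)}}\,\dd r,$$
where an integral over the empty set is zero. We compare $J(\ell),J_\tau,J_{2\tau},\dots,J_{h_*}$ in turn. All norms in {\bf a)}--{\bf c)} are those of $L^{p/2}(\Omega)$.

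\step{a) Estimation of $J(\ell)-J_\tau$.} The domains of integration differ by a set of measure at most $11\tau$, which costs $C\tau$. Let $s=s_\tau(r)$. By \eqref{W1} and \eqref{bern}, replacing $u$ by $z+w^s$ costs $C\lambda\tau^2$. By \eqref{Pi}, replacing $\delta$ by $\delta^s$ costs $C\tau^\gamma$. The remaining integrand $\Pi_g[z+w^s]\,\Pi[\delta^s]-Q^s$ is $\cF_{s+3\tau}$-measurable and centered given $\cF_s$, and its norm is at most $2$. We apply \eqref{burk} to its integrals over the intervals on which $s_\tau$ is constant, and get the bound $C\tau^{1/2}$. Since $\gamma\ge\frac12$ and $\lambda\tau^{3/2}=\lambda^{3\eps/2}$, this shows
$$\|J(\ell)-J_\tau\|_{p/2}\le C\lambda^{3\eps/2}\tau^{1/2}.$$

\step{b) Estimation of $J_h-J_{2h}$ for $2h\le h_*$.} At the cost $Ch$, we restrict both integrals to $[a+2h,b-20h]$. Let $I$ be the intersection of this set with an interval of the grid $a+h\mathbb N$. On $I$, both $s':=s_h(r)$ and $s:=s_{2h}(r)$ are constant, with $s'-2h\le s\le s'-h$ and $I\subset[s'+h,s'+2h]$. We split
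$$Q^{s'}-Q^s=(Q^{s'}-\widetilde Q)+(\widetilde Q-Q^s),\qquad\widetilde Q:=\bE_{s'}\bigl[\Pi_g[z+w^s]\bigr]\,\Pi[\delta^s].$$
The term $\widetilde Q-Q^s$ is $\cF_{s'}$-measurable and centered given $\cF_{s'-2h}$. By \eqref{burk}, its total contribution is at most $Ch^{1/2}$.

For the other term, put $D:=w^{s'}-w^s$. This field and $z+w^s-\Gamma^{s'}$ are $\cF_{s'}$-measurable. Hence Lemma \ref{lem-gauss} $(i)$ gives
\begin{equation}\label{perturb}
|Q^{s'}-\widetilde Q|\le\bigl|\Pi[\delta^{s'}]-\Pi[\delta^s]\bigr|+C\,|\Pi[\delta^s]|\Bigl(\frac{|D_\theta(r)|}{h^{3/2}}+\frac{|q_\theta(r)|}{h^{1/2}}\Bigr),
\end{equation}
where $q_\theta(r):=\ell^{-1}\bigl(D_\theta(r+\ell)-D_\theta(r)\bigr)$. By \eqref{Pi} and \eqref{W1}, the first two terms on the right-hand side have norm at most $Ch^{1/2}$.

To bound the third, write $D=(w-w^s)-(w-w^{s'})$ and apply \eqref{W2} on $[s,s+5h]$ and on $[s',s'+3h]$. This is allowed because $s'\le b-20h$. With Jensen's inequality we get $\int_I\av{|q_\theta|^2}\dd r\le Ch^3$, $\bP$-a.s. The Cauchy--Schwarz inequality, and Minkowski's inequality with $p/2\ge2$, then yield
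$$\Bigl\|\int_I\av{|\Pi[\delta^s]|\,|q_\theta|}\frac{\dd r}{h^{1/2}}\Bigr\|_{p/2}\le Ch\,\Bigl\|\Bigl(\int_I\av{\Pi[\delta^s]^2}\,\dd r\Bigr)^{1/2}\Bigr\|_{p/2}\le Ch^{3/2}.$$
There are at most $T/h$ intervals $I$. Altogether, $\|J_h-J_{2h}\|_{p/2}\le Ch^{1/2}$.

\step{c) Estimation of $J_{h_*}$.} By Lemma \ref{lem-gauss} $(ii)$ and the choice of $h_*$,
$$\|J_{h_*}\|_{p/2}\le Ce^{-c\lambda^\eps}\le C\lambda^{-1}.$$

Summing over the dyadic scales, we obtain $\|J(\ell)\|_{p/2}\le C\lambda^{3\eps/2}h_*^{1/2}+C\lambda^{-1}$. By \eqref{hstar}, this proves \eqref{two-point}.

\step{2) Proof of $(ii)$.} We may assume $\tau\le h_0$, since otherwise $\lambda$ is bounded. Let $s_i:=a+(i-1)\tau$ and $I_i:=[s_i+\tau,s_i+2\tau]$, for those $i\ge1$ with $s_i+4\tau\le b$. The rest of $[a,b]$ has measure at most $4\tau\le4\lambda^{-1/2}$ and may be dropped. Define
$$B_i:=\int_{I_i}\av{f_\theta}\,\dd r,\qquad B_i^0:=\int_{I_i}\av{g\bigl(r,\theta,(z+w^{s_i})_\theta\bigr)\,\delta^{s_i}_\theta}\,\dd r .$$

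\step{a) Estimation of $B_i-B_i^0$.} Put $D^i:=w-w^{s_i}$, so that $z+w^{s_i}=u-D^i$. We expand $g$ around $u$, and use \eqref{W1} and \eqref{bern}. This gives $B_i-B_i^0=T_i+\mathcal R_i$, where
$$T_i:=\int_{I_i}\av{\nabla_yg(r,\theta,u_\theta)\cdot D^i_\theta\;\delta_\theta}\,\dd r,\qquad\|\mathcal R_i\|_p\le C\tau\bigl(\lambda^2\tau^4+\tau^\gamma\bigr)\le C\tau\lambda^{-\nu+4\eps}.$$
Since $D^i_\theta(s_i)=0$, Fubini's theorem shows that
$$T_i=\int_0^{2\tau}\av{(\p_rD^i_\theta)(s_i+\rho)\cdot\mathcal B_i(\rho,\theta)}\,\dd\rho,\qquad\mathcal B_i(\rho,\theta):=\int_{I_i\cap[s_i+\rho,\infty)}\nabla_yg(r,\theta,u_\theta)\,\delta_\theta\,\dd r .$$
We use \eqref{W2}, and the Cauchy--Schwarz inequality in $(\rho,\theta)$ and then in $i$, to get
$$\sum_i|T_i|\le C\tau^{3/2}\Bigl(\frac T\tau\Bigr)^{1/2}\Bigl(\int_0^{2\tau}\sum_i\av{|\mathcal B_i(\rho,\theta)|^2}\,\dd\rho\Bigr)^{1/2}.$$
By \eqref{bern}, the components of $(C\lambda)^{-1}\nabla_yg$ are symbols of frequency $\lambda$. So $(i)$ applies for each fixed $\rho$, and
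$$\Bigl\|\sum_i|T_i|\Bigr\|_p\le C\tau^{3/2}\lambda\cdot\lambda^{-\frac12+2\eps}\le C\lambda^{-\frac12+4\eps}.$$
Consequently,
\begin{equation}\label{B-B0}
\Bigl\|\sum_i|B_i-B_i^0|\Bigr\|_p\le C\lambda^{-\nu+4\eps}.
\end{equation}

\step{b) Estimation of $\sum_iB_i^0$.} Lemma \ref{lem-gauss} $(ii)$ with $h=\tau$ gives
$$\sum_i\|\bE_{s_i}B_i^0\|_p\le Ce^{-c\lambda^{3\eps}}\le C\lambda^{-1}.$$
As $B_i^0$ is $\cF_{s_{i+2}}$-measurable, \eqref{burk} applies to $B_i^0-\bE_{s_i}B_i^0$. Hence
$$\Bigl\|\sum_iB_i^0\Bigr\|_p\le C\Bigl\|\Bigl(\sum_iB_i^2\Bigr)^{1/2}\Bigr\|_p+C\Bigl\|\sum_i|B_i-B_i^0|\Bigr\|_p+C\lambda^{-1}.$$
The first term on the right-hand side is controlled by $(i)$ and Jensen's inequality in $\theta$, and the second by \eqref{B-B0}. A further use of \eqref{B-B0} settles $(ii)$.
\end{proof}

We can now bound the distance between a solution and an approximate solution by the residual of the latter.

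\begin{theorem}\label{thm-stab}
Let $u$ be a solution of \eqref{swe}. Let $\widehat u=z+\widehat w$, where $\widehat w$ is admissible with constant $K$, and put $R:=\widehat w-\cG F(\widehat u)$. Then
$$\nn{u-\widehat u}_T\le C\nn{R}_T .$$
The constant depends on $F$ only through its H\"older norm, and on $\widehat w$ only through $K$.
\end{theorem}

\begin{proof}
Let $\delta:=u-\widehat u=\cG[F(u)-F(\widehat u)]-R$. By Lemma \ref{lem-adm}, $\delta$ is a difference of admissible fields, so $\nn{\delta}_T<\infty$ by \eqref{W1}.

\step{1) A local estimate.} Let $F=F_0+\sum_{\lambda=1,2,4,\dots}F_\lambda$ be a Littlewood--Paley decomposition in the last variable. It converges uniformly, $F_0$ is Lipschitz in that variable, and $F_\lambda$ has frequency $\lambda$ with $\|\nabla_uF_\lambda\|_\infty\le C\lambda^{1-\alpha}$. We write
$$F_\lambda(u)-F_\lambda(\widehat u)=\int_0^1\nabla_uF_\lambda(\widehat u+\vartheta\delta)\,\delta\,\dd\vartheta .$$
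The fields $\widehat u+\vartheta\delta-z$ are admissible, uniformly in $\vartheta$.

Let $a<b\le t$ and take $(t,x)$ as the apex. The entries of $\frac{t-r}{t-a}\nabla_uF_\lambda$, restricted to the cone for $r\in[a,b]$ and divided by $C\lambda^{1-\alpha}$, are symbols. By \eqref{rays}, Lemma \ref{lem-key} $(ii)$ and the trivial bound, we obtain
\begin{equation}\label{local}
\begin{split}
\Bigl\|\int_a^bG_{t-r}\bigl[F(u)-F(\widehat u)\bigr](r)(x)\,\dd r\Bigr\|_p
&\le C(t-a)\nn{\delta}_b\sum_\lambda\lambda^{1-\alpha}\min\{b-a,\lambda^{-\nu+4\eps}\}\\
&\le C(t-a)(b-a)^\kappa\nn{\delta}_b .
\end{split}
\end{equation}
Here $\kappa\in(0,1)$ is chosen with $(1-\kappa)(\nu-4\eps)>1-\alpha$.

\step{2) Conclusion.} For $\mu\ge1$, let $\mathcal N:=\sup_{t\le T}e^{-\mu t}\nn{\delta}_t$. We cut $[s,t]$ at the points $t-j/\mu$, apply \eqref{local} to each piece, and sum the geometric series. This gives
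$$\Bigl\|\int_s^tG_{t-r}\bigl[F(u)-F(\widehat u)\bigr](r)(x)\,\dd r\Bigr\|_p\le C(t-s)\mu^{-\kappa}e^{\mu t}\mathcal N .$$
The corresponding integral over $[0,s]$ is $\cF_s$-measurable, and $\gamma\le1$. Hence both parts of the norm are controlled, and $\mathcal N\le C\mu^{-\kappa}\mathcal N+\nn{R}_T$. It remains to fix $\mu$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-wp}]
{\bf 1) Uniqueness and \eqref{lip-data}.} If $\widehat u$ is a second solution, then $R=0$, and so $u=\widehat u$ by Theorem \ref{thm-stab} and the continuity of paths. If $\widehat u=u'$, then $R$ is the deterministic field $\p_tG_t(u_0'-u_0)+G_t(v_0'-v_0)$. This yields \eqref{lip-data}.

\step{2) Existence.} Mollify $F$ in its last variable to get Lipschitz drifts $F^n$ with uniformly bounded H\"older norms and $\|F^n-F\|_\infty\to0$. Picard iteration gives strong solutions $u^n=z+w^n$. By Theorem \ref{thm-stab}, applied with the drift $F^n$,
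$$\nn{u^n-u^{n'}}_T\le C\|F^n-F^{n'}\|_\infty .$$

Next we show that the $w^n$ are locally equicontinuous, $\bP$-a.s. By the local energy estimate, $(w^n,\p_tw^n)$ is bounded in $L^\infty(0,T;H^1_{\rm loc}\times L^2_{\rm loc})$. Together with \eqref{z-lip} and {\bf (A3)}, this shows that translation by $y\in\bR^3$, $|y|\le 1$, changes $F^n(u^n)(t)$ by at most $C\Lambda|y|^\alpha$ in $L^2_{\rm loc}$. Hence $F^n(u^n)$ is bounded in $L^\infty(0,T;H^\varsigma_{\rm loc})$ for $\frac12<\varsigma<\alpha$, and $w^n$ is bounded in $L^\infty(0,T;H^{1+\varsigma}_{\rm loc})$. Since $H^{1+\varsigma}_{\rm loc}(\bR^3)\subset C^{\varsigma-1/2}_{\rm loc}(\bR^3)$, the bound on $\p_tw^n$ gives equicontinuity in $(t,x)$.

A subsequence of $u^n$ converges $\bP$-a.s. on a countable dense set, and therefore locally uniformly. The limit is a strong solution.
\end{proof}

\section{Strong Rates of Convergence for Scheme \ref{scheme}}\label{sec-5}

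We enlarge the filtration such that all $\xi_n$ are $\cF_0$-measurable.

\begin{theorem}\label{thm-rate}
Assume {\bf (A1)}--{\bf (A3)} with $\alpha\in(\frac12,1]$. Let $u$ be the solution of \eqref{swe}, and let $U_k$ be given by Scheme \ref{scheme}. For every $p<\infty$ there is $C>0$, independent of $k$, such that
\begin{equation}\label{rate}
\sup_{0\le t\le T}\ \sup_{x\in\bR^d}\|u(t,x)-U_k(t,x)\|_p\le Ck^{\alpha+\frac12}.
\end{equation}
\end{theorem}

\begin{remark}
{\bf 1.} The order cannot be improved. For $F=F(t)$, computing $u(T,x)$ amounts to computing $\int_0^T(T-r)F(r)\,\dd r$. By Bakhvalov's lower bound, every deterministic or randomized quadrature that uses $N$ values of $F$ has a worst case mean error of at least $cN^{-\alpha-1/2}$ on the unit ball of $C^\alpha$; see \cite[Ch.~2]{Novak}.

\smallskip\noindent
{\bf 2.} The random times only serve for consistency. Stability is due to $W$. Perturbations of $u$ of size $k^2$ are harmless, since they change $F(u)$ by at most $Ck^{2\alpha}\le Ck^{\alpha+1/2}$.
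\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-rate}]
We may assume $p\ge4$, and we keep the notation of Section \ref{sec-4}.

\step{1) Reduction to Theorem \ref{thm-stab}.} Put $f_n:=F(\xi_n,\cdot,U^n)$ and $\phi_n(t):=G_{t-\xi_n}f_n$. Iterating \eqref{lin-step}--\eqref{kick} gives $U_k=z_k+w_k$, where $w_k:=k\sum_n\phi_n$ and
$$z_k(t):=\p_tG_tu_0+G_tv_0+\sum_{j=1}^M\int_0^t\bigl[G_{t-r^+}e_j+(r^+-r)\,\p_tG_{t-r^+}e_j\bigr]\,\dd\beta_j(r).$$
Here $r^+$ is the minimum of $t$ and of the first $\xi_n\ge r$, so that $0\le r^+-r\le2k$. The bracket is the first order Taylor polynomial of $G_{t-r}e_j$, and $\p_t^2G_te_j$ is bounded. Hence
\begin{equation}\label{zk}
\bE_0\bigl[|z_k(t,x)-z(t,x)|^p\bigr]\le Ck^{2p}\qquad\forall\,t,x .
\end{equation}
Being conditional on $\cF_0$, this bound also holds at points that depend on the $\xi_n$.

The field $w_k$ need not be admissible, so we switch on each impulse gradually. Let
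$$\chi_n(t):=\min\{(t-\xi_n)_+,k\},\qquad\widehat w:=\sum_n\chi_n\phi_n,\qquad\widehat w^s:=\sum_{\xi_n\le s}\chi_n\phi_n,\qquad\widehat u:=z+\widehat w .$$
At any time, at most two indices satisfy $0<t-\xi_n<k$. Thus $\|\widehat w-w_k\|_\infty\le Ck^2$. Moreover, on $[s,s+h]$,
$$\sum_{\xi_n>s}\sup_{[s,s+h]}\chi_n\le\Bigl(\frac hk+2\Bigr)\min\{h,k\}\le3h,\qquad\sum_{\xi_n>s}|\chi_n'\phi_n|\le Ch .$$
These bounds and \eqref{flux2} show that $\widehat w$ is admissible, with a constant independent of $k$. In view of Theorem \ref{thm-stab} and \eqref{zk}, it suffices to prove that $R=\widehat w-\cG F(\widehat u)$ satisfies
\begin{equation}\label{res}
\nn{R}_T\le Ck^{\alpha+\frac12}=Ck^{2-\gamma}.
\end{equation}

\step{2) Decomposition of the residual.} Fix the apex $(t,x)$, and let $L:=\lfloor t/k\rfloor$. Then
$$R(t,x)=\sum_{n<L}R_n+\mathcal O(k^2),\qquad R_n:=k\phi_n(t,x)-\int_{t_n}^{t_{n+1}}G_{t-r}F(\widehat u)(r)(x)\,\dd r,$$
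where the remainder is bounded deterministically. We show in step {\bf 3)} that
\begin{equation}\label{block}
\Bigl\|\sum_{l\le n<L}R_n\Bigr\|_p\le Ck^{\alpha+\frac12}H^\gamma,\qquad H:=t-t_l,\quad 0\le l<L .
\end{equation}
This implies \eqref{res}, as follows. The choice $l=0$ bounds $\|R(t,x)\|_p$. If $t-s\le k$, then \eqref{W1}, applied to $\widehat w$ and to $\cG F(\widehat u)$, gives
$$\|R(t,x)-\bE_sR(t,x)\|_p\le C(t-s)^2\le Ck^{2-\gamma}(t-s)^\gamma .$$
If $t-s>k$, take $l=\lfloor s/k\rfloor$. Then $\sum_{n<l}R_n$ is $\cF_s$-measurable, $H\le2(t-s)$, and $k^2\le k^{2-\gamma}(t-s)^\gamma$. So the same bound follows from \eqref{block}.

\step{3) Proof of \eqref{block}.} Let $\cH_n:=\sigma(\beta_1,\dots,\beta_M,\xi_0,\dots,\xi_{n-1})$. The field $\overline u^n:=z+k\sum_{j<n}\phi_j$ is $\cH_n$-measurable. On $[t_n,t_{n+1}]$ it differs from $\widehat u$ and from $z+w_k$ by at most $Ck^2$. Put
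$$\Psi_n(r):=(t-r)\av{F(\overline u^n)_\theta(r)},\qquad d_n:=k\Psi_n(\xi_n)-\int_{t_n}^{t_{n+1}}\Psi_n(r)\,\dd r .$$

\step{a) Estimation of $R_n-d_n$.} We have $U^n-\overline u^n(\xi_n)=(z_k-z)(\xi_n)$. So \eqref{rays}, \eqref{zk} and {\bf (A3)} give $\|R_n-d_n\|_p\le CkH\,k^{2\alpha}$. The sum over $l\le n<L$ is at most $CH^2k^{2\alpha}\le Ck^{\alpha+1/2}H^\gamma$.

\step{b) Estimation of $\sum_nd_n$.} The $d_n$ are martingale differences with respect to $(\cH_n)$, and $|d_n|$ is at most $k$ times the oscillation of $\Psi_n$ on $[t_n,t_{n+1}]$. Let
$$a_n:=\int_{t_n}^{t_{n+1}}(t-r)^2\av{|\p_r(w_k)_\theta|^2}\,\dd r .$$
Lemma \ref{lem-flux}, with the second entry in the minimum, and Minkowski's inequality give $\sum_{l\le n<L}a_n\le CH$, $\bP$-a.s.

For $n\le L-2$ we have $t-r\ge\frac12(t-t_n)$ on $[t_n,t_{n+1}]$. By \eqref{z-lip}, the mean over $\theta$ of the oscillation of $\overline u^n_\theta$ on this interval is therefore at most $Ck\Lambda+2(ka_n)^{1/2}/(t-t_n)$. With {\bf (A3)} and Jensen's inequality we infer
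$$|d_n|\le Ck\bigl(k+H\Lambda k^\alpha+H^{1-\alpha}(ka_n)^{\alpha/2}\bigr).$$
This also holds for $n=L-1$, where $|d_n|\le Ck^2$. There are at most $H/k$ indices, so $\sum_na_n^\alpha\le C(H/k)^{1-\alpha}H^\alpha$ by H\"older's inequality. Since $k\le H$, we arrive at
$$\sum_{l\le n<L}|d_n|^2\le C\bigl(k^3H+\Lambda^2k^{1+2\alpha}H^3+k^{1+2\alpha}H^{3-2\alpha}\bigr)\le C\Lambda^2k^{1+2\alpha}H^{2\gamma}.$$
Now \eqref{burk} yields \eqref{block}.
\end{proof}

\section{Failure of uniqueness below the exponent $\frac12$}\label{sec-6}

\begin{theorem}\label{thm-neg}
Let $0<\alpha<\frac12$. In each of the cases
\begin{itemize}
\item[$(i)$] $m=1$, $W=\beta_1$, $u_0=v_0=0$, with $F=F(t,u)$,
\item[$(ii)$] $m=2$, $W=(\beta_1,\beta_2)$, $u_0=0$, $v_0=(0,1)$, with $F=F(u)$,
\end{itemize}
there is a drift satisfying {\bf (A3)} such that, on some stochastic basis, \eqref{swe} has two solutions which are driven by the same $W$ and differ with positive probability. Both solutions are constant in space, and \eqref{sde} has no strong solution.
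\end{theorem}

\begin{remark}
{\bf 1.} For such a drift, no sequence of adapted functionals of $W$ converges in probability to a solution of \eqref{sde}.

\smallskip\noindent
{\bf 2.} The drift is chosen at random. A force of size $\lambda^{-\alpha}$ that decorrelates over distances and times $1/\lambda$ changes the relative velocity of two particles by about $\lambda^{-\alpha-1/2}$. For $\alpha<\frac12$ this is much more than $1/\lambda$, so the separation can be passed on to a coarser scale. Random multiscale drifts and the Berry--Esseen theorem are used in \cite{HCR} to disprove pathwise uniqueness for first order equations.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-neg}]
We construct a bounded $\alpha$-H\"older function $\Phi$ on $\bR^2$ and consider
\begin{equation}\label{clock}
\dot X(t)=\int_0^t\Phi\bigl(\chi(r),X(r)\bigr)\,\dd r+\beta_1(t),\qquad X(0)=0 .
\end{equation}
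In case $(i)$ we take $F=\Phi$ and $\chi(t)=t$. In case $(ii)$ we take $F(u)=(\Phi(u_2,u_1),0)$, and $\chi(t)=t+\int_0^t\beta_2\,\dd r$ is the second component of the solution. Since $G_t1=t$, solutions of \eqref{clock} yield solutions of \eqref{swe}.

\step{1) The random drift.} Let $0\le\phi\in C_c^\infty(0,1)$ with $\int\phi=1$. With an auxiliary two-sided Brownian motion $B$, put
$$\eta(y):=\int\phi(y-y')\,{\rm sign}\bigl(B(y'+1)-B(y')\bigr)\,\dd y'.$$
This field is stationary and centered, with positive variance. Both $\eta$ and $\eta'$ are bounded by a deterministic constant, and $\eta(y_1),\eta(y_2)$ are independent if $|y_1-y_2|\ge2$. Let $\eta_{j,i}$ be independent copies of $\eta$. They are defined on a separate probability space with measure $\mathbf P$.

In this section, $\eps:=(\frac12-\alpha)/5$. Define
$$\lambda_j:=\exp\bigl((1+\eps)^j\bigr),\quad y_j:=\lambda_j^{-\eps},\quad n_j:=\lceil\lambda_j^{1-4\eps}\rceil,\quad q_j:=\lambda_j^{-1-\alpha}n_j^{1/2},\quad\mu_j:=\lambda_j^{\eps/10}.$$
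Then $\lambda_{j+1}=\lambda_j^{1+\eps}$ and $y_{j-1}/y_j\to\infty$, and $q_j$ is comparable to $\lambda_j^{-1+3\eps}$. For a large $j_0$, set
$$\Phi:=\sum_{j\ge j_0}\Phi_j,\qquad\Phi_j(y,X):=\lambda_j^{-\alpha}\sum_{i=0}^{n_j-1}\phi\bigl(\lambda_j(y-y_j)-i\bigr)\,\eta_{j,i}(\lambda_jX).$$
The terms have disjoint supports in $y$. Each is bounded by $C\lambda_j^{-\alpha}$ and has gradient bounded by $C\lambda_j^{1-\alpha}$. Hence every realization of $\Phi$ is bounded and $\alpha$-H\"older continuous.

Let $X^J$ be the solution of \eqref{clock} with the Lipschitz drift $\sum_{j_0\le j\le J}\Phi_j$. For $J>j_0$, put $\delta:=X^J-X^{J-1}$. We claim that there is $c_*>0$ such that
\begin{equation}\label{sep}
(\bP\otimes\mathbf P)\Bigl(\sup_{t\le T}|\delta(t)|\ge c_*\Bigr)\ge\frac12\qquad\forall\,J>j_0 .
\end{equation}

Choose $t_*\le\min\{T,\frac18\}$ such that, with probability at least $\frac34$, $|\beta_l(t)|\le t^{1/3}$ for all $l$ and all $t\le t_*$. In steps {\bf 2)} and {\bf 3)} we fix such a path of the noise; the constants depend neither on it nor on $J$ and $j_0$. Then $\frac12\le\dot\chi\le\frac32$ on $[0,t_*]$. For $j_0$ large, the times
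$$r_{j,i}:=\chi^{-1}(y_j+i/\lambda_j),\qquad r_j:=r_{j,0}\qquad(j\ge j_0-1,\ 0\le i\le n_j)$$
lie in $[0,t_*]$, are comparable to $y_j$, and satisfy $r_{j,n_j}\le r_{j-1}/2$ for $j\ge j_0$. The force $\Phi_j$ acts only on the \emph{window} $[r_j,r_{j,n_j}]$, whose length is at most $C\lambda_j^{-4\eps}$. Let $\cH_{j,i}$ be generated by the copies of $\eta$ that act before time $r_{j,i}$.

\step{2) The effect of one window.} Let $X$ be $X^J$ or $X^{J-1}$, and suppose that $\Phi_j$ is part of its drift. Write $\lambda=\lambda_j$. On $[r_{j,i},r_{j,i+1}]$, let $X^0$ be the continuation of $X$ from time $r_{j,i}$ without drift. It is $\cH_{j,i}$-measurable, and
$$|X-X^0|\le C\lambda^{-2-\alpha},\qquad|\dot X^0|\le Cy_j^{1/3}=C\lambda^{-\eps/3}.$$
Let $\psi$ be a deterministic function with $\frac12\le\psi\le1$ on the window. Then
\begin{equation}\label{slot}
\int_{r_{j,i}}^{r_{j,i+1}}\psi\,\Phi_j(\chi,X)\,\dd t=\lambda^{-1-\alpha}\Bigl(c_i\,\eta_{j,i}\bigl(\lambda X(r_{j,i})\bigr)+d_i+\mathcal O(\lambda^{-1-\alpha})\Bigr),
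\end{equation}
where, with $\omega_i(t):=\lambda\psi(t)\,\phi\bigl(\lambda(\chi(t)-y_j)-i\bigr)$,
$$c_i:=\int\omega_i\,\dd t\in[\tfrac13,2],\qquad d_i:=\int\omega_i(t)\bigl[\eta_{j,i}(\lambda X^0(t))-\eta_{j,i}(\lambda X(r_{j,i}))\bigr]\,\dd t .$$
The first two terms in \eqref{slot} are bounded and centered given $\cH_{j,i}$, and $|d_i|\le C\lambda^{-\eps/3}$.

We take $\psi=1$, apply Doob's inequality on each window, and use that $\sum_{j'\ge j}q_{j'}\le Cq_j$. This shows that $\sup_{t\le r_{j-1}}|\dot\delta(t)|$ has $L^2(\mathbf P)$-norm at most $Cq_j$. Therefore
\begin{equation}\label{Bj}
\mathbf P(B_j^c)\le C\mu_j^{-2},\qquad B_j:=\Bigl\{\sup_{t\le r_{j-1}}|\dot\delta(t)|\le q_j\mu_j\Bigr\}.
\end{equation}

\step{3) Propagation of the separation.} For $j_0-1\le j<J$, let
$$A_j:=\bigl\{|\delta(r_j)|\ge r_j\,q_{j+1}/\mu_{j+1}\bigr\}.$$
Let $j_0\le j<J$ and $\lambda=\lambda_j$. On $A_j$ we have $|\delta(r_j)|\ge c\lambda^{-1+4\eps/5}$. On $B_j$, the oscillation of $\delta$ on the window is at most $C\lambda^{-1-9\eps/10}$. Hence, for $j_0$ large, $|\delta|\ge2/\lambda$ throughout the window on $A_j\cap B_j$. Define
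$$\zeta_i:=\begin{cases}\eta_{j,i}\bigl(\lambda X^J(r_{j,i})\bigr)-\eta_{j,i}\bigl(\lambda X^{J-1}(r_{j,i})\bigr)&\mbox{if }|\delta(r_{j,i})|\ge2/\lambda,\\ \eta_{j,i}(0)-\eta_{j,i}(2)&\mbox{otherwise.}\end{cases}$$
Given $\cH_{j,i}$, the law of $\zeta_i$ is that of $\eta(0)-\eta(2)$. So the $\zeta_i$ are independent and identically distributed, and independent of $\cH_{j,0}$.

We integrate the equation for $\ddot\delta$ twice over $[r_j,r_{j-1}]$, and use \eqref{slot} with $\psi(t)=1-t/r_{j-1}$. On $A_j\cap B_j$ this gives
$$\frac{\delta(r_{j-1})}{r_{j-1}q_j}=Y+n_j^{-1/2}\sum_{i=0}^{n_j-1}c_i\zeta_i+E,$$
where $Y$ is $\cH_{j,0}$-measurable and $\|E\|_{L^2(\mathbf P)}\le C\lambda^{-\eps/3}$. By the Berry--Esseen theorem, the normalized sum lies in a given interval of length $4/\mu_j$ with probability at most $C(\mu_j^{-1}+n_j^{-1/2})$. With Chebyshev's inequality for $E$, we conclude that
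\begin{equation}\label{Aj}
\mathbf P(A_j\cap B_j\cap A_{j-1}^c)\le C\bigl(\mu_j^{-1}+n_j^{-1/2}+\mu_j^2\lambda_j^{-2\eps/3}\bigr)\le C\mu_j^{-1}.
\end{equation}

On the window $j=J$, only $X^J$ is forced. The same argument with $\zeta_i:=\eta_{J,i}(\lambda_JX^J(r_{J,i}))$ needs no previous separation and gives $\mathbf P(A_{J-1}^c)\le C\mu_J^{-1}$. Together with \eqref{Bj} and \eqref{Aj}, this yields
$$\mathbf P(A_{j_0-1}^c)\le C\sum_{j\ge j_0}\mu_j^{-1}\le\frac13$$
for $j_0$ large. Since $r_{j_0-1}\ge\frac23y_{j_0-1}$, claim \eqref{sep} follows.

\step{4) Conclusion.} By \eqref{sep} and Fatou's lemma, there is a realization of $\Phi$ with
$$\limsup_{J\to\infty}\bP\Bigl(\sup_{t\le T}|X^J-X^{J-1}|\ge c_*\Bigr)\ge\frac12 .$$
We fix this realization. The laws of $(X^J,X^{J-1},W)$ on the space of continuous paths are tight, and the truncated drifts converge uniformly to $\Phi$. Along a subsequence that attains the upper limit, we obtain a limit in law $(X,X',W)$. Both $X$ and $X'$ solve \eqref{clock}, and $W$ is a Brownian motion for the joint filtration. By the portmanteau theorem, $\sup_t|X-X'|\ge c_*$ with probability at least $\frac12$.

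Finally, by Girsanov's theorem all solutions of \eqref{sde} have the same joint law with their driving noise. If one of them were a function of the noise, all of them would be the same function of it. This contradicts $X\ne X'$.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem-flux} and \ref{lem-gauss}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem-flux}]
First let $f\in C_c^\infty(\bR^3)$, and let $\mathcal E(r)$ be the energy of $\phi(r)$ in the ball with center $x_0$ and radius $t_0-r$. Since $\p_r\phi_\theta=\p_t\phi-\theta\cdot\nabla\phi$, the energy identity gives
$$-\mathcal E'(r)\ge2\pi(t_0-r)^2\av{|\p_r\phi_\theta|^2}\qquad(\rho<r<t_0).$$
As $\mathcal E(\rho)\le\frac12\|f\|_{L^2}^2$, the left-hand side of \eqref{flux} is at most $C\|f\|_{L^2}^2$. By mollification and weak compactness, this bound and the absolute continuity extend to continuous $f$ with compact support.

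Now let $f\in C_b(\bR^3)$ and $\varrho:=\min\{r_2-\rho,t_0-r_1\}$. The value $\phi_\theta(r)$ only depends on $f$ at points $y$ with
$$t_0-\rho-2\min\{r-\rho,t_0-r\}\le|y-x_0|\le t_0-\rho .$$
For $r\in[r_1,r_2]$ these points lie in a shell of thickness $2\varrho$. We multiply $f$ by a cutoff that equals $1$ on this shell and vanishes outside its $\varrho$-neighborhood. This does not change $\phi_\theta$ on $[r_1,r_2]$, and afterwards $\|f\|_{L^2}^2\le C\varrho(t_0-\rho)^2\|f\|_\infty^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-gauss}]
We have $\Gamma_\theta^s(r')=\sum_j\int_s^{r'}(r'-\rho)\,\overline e_j(r',\rho)\,\dd\beta_j(\rho)$, where $\overline e_j(r',\rho)$ is the mean of $e_j$ over the sphere with center $x_0+(t_0-r')\theta$ and radius $r'-\rho$. This mean is Lipschitz in $r'$. For $\rho\in[r-h,r]$ and $r'\in[r,r+\ell]$ it equals $e_j(y)+\mathcal O(h)$, with $y:=x_0+(t_0-r)\theta$. We keep only the contribution of $\rho=r-h\varsigma$ with $\varsigma\in[0,1]$. For $\zeta=(\zeta_1,\zeta_2)\in\bR^{2m}$, this gives
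$${\rm Var}\Bigl(\frac{\zeta_1\cdot\Gamma_1}{h^{3/2}}+\frac{\zeta_2\cdot(\Gamma_2-\Gamma_1)}{\ell\,h^{1/2}}\Bigr)\ge\sum_j\int_0^1\bigl((\varsigma\zeta_1+\zeta_2)\cdot e_j(y)+\mathcal O(h|\zeta|)\bigr)^2\,\dd\varsigma\ge c|\zeta|^2,$$
by {\bf (A2)}, provided that $h_0$ is small.

A Gaussian law with covariance at least $c\,{\rm Id}$ has total variation distance at most $C|y|$ from its translate by $y$. This proves $(i)$.

The variance bound and $\ell\le h$ also show that ${\rm Cov}(\Gamma_1)\ge ch^3\,{\rm Id}$ and ${\rm Cov}(\Gamma_1,\Gamma_2)\ge ch\ell^2\,{\rm Id}$. So each of these vectors is, in law, the sum of an isotropic Gaussian vector with the indicated covariance and an independent Gaussian vector. We integrate out the isotropic part first, and $(ii)$ follows from \eqref{bern}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACLW} R.~Anton, D.~Cohen, S.~Larsson, and X.~Wang, \emph{Full discretization of semilinear stochastic wave equations driven by multiplicative noise}, SIAM J. Numer. Anal. 54 (2016).

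\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, and R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BDMP} A.-M.~Bogso, M.~Dieye, O.~Menoukeu Pamen, and F.~Proske, \emph{Smoothness of solutions of hyperbolic stochastic partial differential equations with $L^\infty$-vector fields}, arXiv:2212.08466.

\bibitem{CLS} J.~Cao, B.~Li, and K.~Schratz, \emph{Computing rough solutions of the stochastic nonlinear wave equation}, arXiv:2412.14644.

\bibitem{CJ} N.~Champagnat and P.-E.~Jabin, \emph{Well posedness in any dimension for Hamiltonian flows with non BV force terms}, Comm. Partial Differential Equations 35 (2010).

\bibitem{CdR} P.-E.~Chaudru de Raynal, \emph{Strong existence and uniqueness for degenerate SDE with H\"older drift}, Ann. Inst. Henri Poincar\'e Probab. Stat. 53 (2017).

\bibitem{CHJS} J.~Cui, J.~Hong, L.~Ji, and L.~Sun, \emph{Energy-preserving exponential integrable numerical method for stochastic cubic wave equation with additive noise}, arXiv:1909.00575.

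\bibitem{Davie} A.~M.~Davie, \emph{Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007).

\bibitem{FFPV} E.~Fedrizzi, F.~Flandoli, E.~Priola, and J.~Vovelle, \emph{Regularity of stochastic kinetic equations}, Electron. J. Probab. 22 (2017).

\bibitem{FLV} X.~Feng, Y.~Li, and L.~Vo, \emph{Optimal order time discretizations for stochastic semilinear wave equations with multiplicative noise}, arXiv:2408.13134.

\bibitem{FPP} X.~Feng, A.~A.~Panda, and A.~Prohl, \emph{Higher order time discretization for the stochastic semilinear wave equation with multiplicative noise}, arXiv:2205.07393.

\bibitem{Ger} M.~Gerencs\'er, \emph{Regularisation by regular noise}, Stoch. Partial Differ. Equ. Anal. Comput. 11 (2023).

\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988).

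\bibitem{HCR} E.~Hess-Childs and K.~Rowan, \emph{Sharp pathwise nonuniqueness for additive SDEs}, preprint.

\bibitem{Klioba} K.~Klioba, \emph{Strong convergence rates of tamed exponential Euler schemes for superlinear hyperbolic SPDEs}, arXiv:2609.08872.

\bibitem{KW} R.~Kruse and Y.~Wu, \emph{Error analysis of randomized Runge--Kutta methods for differential equations with time-irregular coefficients}, Comput. Methods Appl. Math. 17 (2017).

\bibitem{Le} K.~L\^e, \emph{A stochastic sewing lemma and applications}, Electron. J. Probab. 25 (2020).

\bibitem{LWX} Y.~Li, S.~Wu, and Y.~Xing, \emph{Finite element approximations of a class of nonlinear stochastic wave equations with multiplicative noise}, J. Sci. Comput. (2022).

\bibitem{MP} F.~Masiero and E.~Priola, \emph{Well-posedness of semilinear stochastic wave equations with H\"older continuous coefficients}, J. Differential Equations 263 (2017).

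\bibitem{Novak} E.~Novak, \emph{Deterministic and Stochastic Error Bounds in Numerical Analysis}, Lecture Notes in Math. 1349, Springer, 1988.

\bibitem{Walsh} J.~B.~Walsh, \emph{On numerical solutions of the stochastic wave equation}, Illinois J. Math. 50 (2006).

\bibitem{WZ} F.-Y.~Wang and X.~Zhang, \emph{Degenerate SDE with H\"older--Dini drift and non-Lipschitz noise coefficient}, SIAM J. Math. Anal. 48 (2016).

\end{thebibliography}

\end{document}
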